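\documentclass[11pt]{article}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype,enumitem}
\usepackage[hidelinks]{hyperref}
\newcommand{\str}[1]{\mathbf{#1}}
\newcommand{\Age}{\operatorname{Age}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\setlist{nosep}
\title{Precompact Ramsey expansions\\ of amenable binary structures}
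\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that a homogeneous structure in a finite binary relational language
has a precompact Ramsey expansion whenever its automorphism group is amenable.
In particular, every amalgamation class with EPPA in such a language has one.
For binary languages this proves a conjecture of Hubi\v cka, Kone\v cn\'y and
Ne\v set\v ril and answers a question of Ivanov positively; both were recently
settled negatively in general. Nothing is assumed about forbidden
substructures, algebraicity or imaginaries. The theorem is a consequence of two
independent results. The algebraically closed sets of imaginaries of any binary
homogeneous structure form a distributive lattice, and any $\omega$-categorical
structure with this property and an amenable automorphism group has finite
Ramsey degrees.
\end{abstract}

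\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\mathcal C$ be a class of finite structures. A member $\str A$ has
\emph{Ramsey degree} at most $t$ if, given $\str B\in\mathcal C$ and a finite
set of colours, one can find $\str C\in\mathcal C$ such that any colouring of
the embeddings of $\str A$ into $\str C$ takes at most $t$ values inside some
copy of $\str B$. The class is \emph{Ramsey} if all its degrees equal one. For
a Fra\"iss\'e class, all degrees are finite exactly when there is a
\emph{precompact Ramsey expansion}: a Ramsey class obtained by adding
relations, with finitely many choices on each member. This is also equivalent
to metrisability of the universal minimal flow of the automorphism group of
the limit \cite{KPT,Zucker}.

Beginning with the theorem of Ne\v set\v ril--R\"odl and Abramson--Harrington
\cite{NR,AH}, such expansions were found for a long list of classes; see the
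survey \cite{HK}. Bodirsky, Pinsker and Tsankov \cite{BPT} asked whether they
always exist. Evans, Hubi\v cka and Ne\v set\v ril \cite{EHN} gave an
$\omega$-categorical counterexample. Its automorphism group is not amenable,
and this left open whether amenability is sufficient. A stronger hypothesis is
the \emph{extension property for partial automorphisms} (\emph{EPPA}): each
member of the class lies in a member whose automorphisms extend all its partial
automorphisms.

Neither hypothesis is sufficient in general. Brenner, Hubi\v cka, Jahel and
Ne\v set\v ril \cite{BHJN} showed that BANANA, the class of bilinear pairings
over $\mathbb F_2$, has EPPA and infinite Ramsey degrees. Its language contains
function symbols. Bodirsky, Hubi\v cka and Kone\v cn\'y \cite{BHK} then found
an example with an amenable group in a finite relational language of arity
four. It consists of two trees with a common set of levels, and a variant of it
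refutes Thomas' conjecture \cite{CFKP}.

The binary case contains the classical examples of the subject, such as graphs,
digraphs, partial orders and metric spaces, and it remains open. We call a
countable structure \emph{binary homogeneous} if it is homogeneous in a finite
relational language whose symbols have arity at most two.

\begin{question}[{Bodirsky--Hubi\v cka--Kone\v cn\'y \cite[Section~5.1]{BHK}}]
\label{q:binary}
Does the age of every binary homogeneous structure have a precompact Ramsey
expansion?
\end{question}

We answer this positively whenever the automorphism group is amenable. So the
phenomenon discovered in \cite{BHJN,BHK} has no binary instance.

\begin{theorem}\label{thm:main}
Let $\str M$ be a binary homogeneous structure such that $\Aut(\str M)$ is
amenable. Then:
\begin{enumerate}[label=\textup{(\roman*)}]
\item every member of $\Age(\str M)$ has finite Ramsey degree;
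\item $\Age(\str M)$ has a precompact Ramsey expansion with the expansion
property;
\item $\str M$ has an $\omega$-categorical expansion with extremely amenable
automorphism group, and the universal minimal flow of $\Aut(\str M)$ is
metrisable.
\end{enumerate}
\end{theorem}

The proof separates the two hypotheses. Call an $\omega$-categorical structure
\emph{distributive} if the algebraic closures of finite sets in
$\str M^{\rm eq}$ form a distributive lattice with finite principal ideals
(Definition~\ref{def:distributive}).

\begin{theorem}\label{thm:binary}
Every binary homogeneous structure is distributive.
\end{theorem}

\begin{theorem}\label{thm:distributive}
Every countable distributive $\omega$-categorical structure with amenable
automorphism group has finite Ramsey degrees.
\end{theorem}

Theorem~\ref{thm:binary} does not assume amenability.
Theorem~\ref{thm:distributive} allows any countable language; the structure is
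regarded as homogeneous in the language of all its definable relations.

\paragraph{Questions answered.}
Hubi\v cka, Kone\v cn\'y and Ne\v set\v ril \cite[Conjecture~1.7]{HKN}
conjectured that EPPA and strong amalgamation imply the existence of a
precompact Ramsey expansion. BANANA refutes this in general. For binary
languages the conjecture is true, and strong amalgamation is not needed.

\begin{corollary}\label{cor:eppa}
Every Fra\"iss\'e class with EPPA in a finite binary relational language has a
precompact Ramsey expansion.
\end{corollary}

Ivanov \cite{Ivanov} (see \cite[Question~7.3]{EHN}) asked whether an
$\omega$-categorical structure with amenable automorphism group has an
$\omega$-categorical expansion with extremely amenable automorphism group.
Theorem~\ref{thm:main}(iii) gives a positive answer for homogeneous structures
in finite languages of arity two. By \cite{BHK}, the answer is negative in
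arity four.

\paragraph{Comparison with earlier results.}
The known Ramsey expansions of binary structures start from a description of
the class. For homogeneous digraphs and metrically homogeneous graphs they are
obtained from catalogues \cite{JLNW,Aranda}. The general theorem of
Hubi\v cka and Ne\v set\v ril \cite{HN} requires one to verify that the
completion of partial structures is a local problem. Binary homogeneous
structures have not been classified, and Theorem~\ref{thm:main} needs neither
kind of information. In particular, the class may have infinitely many minimal
forbidden substructures.

The closest predecessor of Theorem~\ref{thm:binary} is the theorem of Koponen
\cite{Koponen} that binary homogeneous structures with \emph{simple} theory are
one-based and have trivial dependence. We use Simon's observation \cite{Simon}
that all binary homogeneous structures have finite thorn-rank.

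The proof of Theorem~\ref{thm:distributive} is probabilistic. It rests on a
conditional independence theorem of Jahel and Tsankov \cite{JT}, which comes
from Tsankov's classification of unitary representations \cite{Tsankov}. Our
main intermediate result, Proposition~\ref{prop:scaffold}, is in the spirit of
the Aldous--Hoover theorem \cite{Aldous} and of its relative versions
\cite{Ackerman,CT}, which assume higher amalgamation or freeness. Two devices
are adapted from additive combinatorics and ergodic theory: the box norms of
Gowers \cite{Gowers}, with their dual functions, and the sated extensions of
Austin \cite{Austin}.

\paragraph{Open questions.}
We do not settle Question~\ref{q:binary} for nonamenable groups. We also do not
show that the expansion can be taken in a finite language. The conjecture of
Hubi\v cka, Kone\v cn\'y and Ne\v set\v ril remains open for finite relational
languages of higher arity, where by Theorem~\ref{thm:distributive} a
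counterexample cannot be distributive.

\paragraph{How the proof works.}
Amenability turns a colouring into an invariant random colouring. Suppose that
the random colouring of a finite set could be generated face by face, with each
face depending only on its own boundary. Then the same rule could be run on an
abstract Ramsey witness, whether or not that witness embeds in $\str M$. Every
copy of the target would receive a colouring that really occurs, and one of
these copies would have few colours.

Such a rule need not exist. For example, the parity of a triangle may be
determined although its edges are pairwise independent. We repair this by
attaching auxiliary parameters to the faces. The Cauchy--Schwarz inequality
shows that every correlation is witnessed by boundedly many parameters. We then
move the witnesses, in boundedly many steps, into the parameters attached to
the boundary. The bounds depend neither on the colouring nor on the target, and
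so they bound the Ramsey degree.

Section~\ref{sec:prelim} fixes the terminology. Section~\ref{sec:binary} proves
Theorem~\ref{thm:binary}. Sections~\ref{sec:systems} and~\ref{sec:moving}
develop the probabilistic argument, and Section~\ref{sec:degrees} completes the
proofs.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\str M$ is a countable $\omega$-categorical structure and
$G=\Aut(\str M)$, with the topology of pointwise convergence. We write
$[n]=\{1,\ldots,n\}$.

\paragraph{Ramsey degrees and expansions.}
Let the tuple $a$ enumerate a finite substructure of $\str M$, and identify its
embeddings with the orbit $Ga$. By compactness, its Ramsey degree is at most
$t$ if and only if, for every finite colouring of $Ga$ and every finite
$B\subseteq M$, the tuples from $Ga$ inside some translate $gB$ receive at most
$t$ colours. Expansions are hereditary and reasonable, as in \cite{BHJN}. They
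enter only through the following theorem.

\begin{theorem}[{Zucker \cite[Theorem~8.14]{Zucker}}]\label{thm:zucker}
For a relational Fra\"iss\'e class the following are equivalent: all Ramsey
degrees are finite; there is a precompact Ramsey Fra\"iss\'e expansion with the
expansion property; the automorphism group of the limit has metrisable
universal minimal flow.
\end{theorem}

\paragraph{Imaginaries.}
An \emph{imaginary} is an element of $\str M^{\rm eq}$. A finite tuple of
imaginaries is regarded as an imaginary, and tuples from $M$ are called
\emph{real}. Algebraic closure is always taken in $\str M^{\rm eq}$. A
\emph{closed set} is a set $\acl(t)$, and $t$ is a \emph{generator} of it. For
closed sets put $A\vee B=\acl(A\cup B)$. We write $G_t$ for the stabiliser of
$t$ and $G_A$ for the pointwise stabiliser of $A$. \emph{Conjugate over $A$}
means conjugate under $G_A$.

By $\omega$-categoricity, each sort has finitely many $G$-orbits and meets each
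closed set in a finite set, and the open subgroups of $G$ are the groups $G_t$.
We use three further standard facts about closed sets $A,B,C$.
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item\label{F1} The group $G_A$ has finitely many orbits on each sort, namely
the strong types over $A$, and each is definable over an element of $A$. In
particular, an imaginary with finite $G_A$-orbit belongs to $A$.
\item\label{F2} If $t_1,\ldots,t_k\notin C$, then some $g\in G_C$ has
$gt_i\notin B$ for all $i$. This is Neumann's lemma.
\item\label{F3} An open subgroup containing $G_A$ and $G_B$ contains
$G_{A\cap B}$. Indeed, it is some $G_t$, and $t\in A\cap B$ by \ref{F1}.
\end{enumerate}

\begin{definition}\label{def:distributive}
The structure $\str M$ is \emph{distributive} if its closed sets form a
distributive lattice under $\vee$ and $\cap$, and each of them has finitely
many closed subsets.
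\end{definition}

In that case we call the join-irreducible closed sets \emph{pieces}; the least
closed set $\acl(\emptyset)$ is not a piece. Let $P$ be the set of pieces,
ordered by inclusion, and let $P(A)$ be the set of pieces contained in $A$. By
Birkhoff's theorem, $A\mapsto P(A)$ identifies the closed sets with the finite
down-sets of $P$, and turns $\vee$ and $\cap$ into union and intersection. The
\emph{size} of $A$ is $|P(A)|$. Every piece is contained in the closure of a
single point of $M$. Hence there are finitely many $G$-orbits of closed sets of
any given size. Applying \ref{F2} to generators of pieces gives:
\begin{enumerate}[label=\textup{(F\arabic*)},start=4]
\item\label{F4} If $\str M$ is distributive and $C\subseteq A\cap B$, then some
$g\in G_C$ has $gA\cap B=C$.
\end{enumerate}
An imaginary $t$ is \emph{tidy} if $G_t$ fixes each piece of $\acl(t)$ setwise.
Every closed set has a tidy generator, and tuples of tidy imaginaries are tidy.

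\paragraph{Invariant measures.}
The group $G$ is \emph{amenable} if every continuous action on a nonempty
compact Hausdorff space has an invariant regular Borel probability measure.
Equivalently, every continuous affine action on a nonempty compact convex set
has a fixed point.

A \emph{system} is a compact metrisable $G$-flow $X$ with an invariant Borel
probability measure $\mu$. Functions on $X$ are real-valued, and null sets are
ignored. The group acts on functions by $(g\phi)(x)=\phi(g^{-1}x)$. Let $\cF_t$
be the $\sigma$-algebra of $G_t$-invariant sets, and put
$\cF_A=\bigvee_{t\in A}\cF_t$ for a closed set $A$. The corresponding
conditional expectations are $\E_t$ and $\E_A$. By the mean ergodic theorem,
$\E_t\phi$ lies in the $L^2$-closed convex hull of $G_t\phi$.

\begin{theorem}[{Jahel--Tsankov \cite[Theorem~3.4]{JT}}]\label{thm:JT}
In every system and for all closed sets $A,B$, the $\sigma$-algebras $\cF_A$
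and $\cF_B$ are conditionally independent over $\cF_{A\cap B}$.
\end{theorem}

\section{Binary structures are distributive}\label{sec:binary}

In this section $\str M$ is binary homogeneous. Thus two real tuples are
conjugate as soon as corresponding pairs of entries have the same type.

\subsection{The rank}

The rank below is thorn-rank, and its properties are known; see \cite{Simon}.
We include the short proofs for the definition that we use. A \emph{ladder} of
length $n$ for $A$ over $C$ is a sequence of closed sets
\[
 C\subseteq D_1\subsetneq E_1\subseteq D_2\subsetneq E_2\subseteq\cdots
 \subseteq D_n\subsetneq E_n,\qquad E_i\subseteq D_i\vee A.
\]
Let $\rk(A/C)$ be the supremum of the lengths of ladders, and write $\rk(A)$
when $C=\acl(\emptyset)$. The rank increases with $A$, decreases with $C$, and
vanishes exactly when $A\subseteq C$.

\begin{lemma}\label{lem:rank}
For all closed sets $A,B,C$:
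\begin{enumerate}[label=\textup{(\roman*)}]
\item $\rk(A/C)$ is finite;
\item some $g\in G_C$ has $\rk(gA/B\vee C)=\rk(A/C)$;
\item $\rk(A\vee B/C)=\rk(A/B\vee C)+\rk(B/C)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a ladder for $A$ over $C$ and elements $e_i\in E_i\setminus D_i$. For
$i=1,\ldots,n$ in turn, choose a finite $d_i\subseteq M$ containing $d_{i-1}$
with $B\vee D_i\subseteq\acl(d_i)$. Then use \ref{F2} to move $A$, the ladder
and the $e_j$ by an element of $G_{D_i}$ so that $e_i\notin\acl(d_i)$. Later
moves fix $E_i$ pointwise. At the end $A$ has been replaced by a conjugate over
$C$, for which the sets $\acl(d_i)\subsetneq\acl(d_i)\vee E_i$ form a ladder
over $B\vee C$. So (ii) follows once we have (i).

Keep this notation, and choose a real tuple $x$ with $A\subseteq\acl(x)$. The
orbit $O_i$ of $e_i$ under $G_{d_ix}$ is finite and disjoint from $\acl(d_i)$.
By \ref{F2}, there is a conjugate $x_i$ of $x$ over $\acl(d_i)$ with
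$O_i\cap\acl(d_ix_i)=\emptyset$. For $j>i$ we have $e_i\in\acl(d_j)$, and
therefore $e_i\in\acl(d_ix_j)$. If $xx_i$ and $xx_j$ had the same type, then so
would $d_ixx_i$ and $d_ixx_j$, because the language is binary. This is
impossible, since only one of $\acl(d_ix_i)$ and $\acl(d_ix_j)$ meets $O_i$.
Thus $n$ is at most the number of types of $2|x|$-tuples, proving (i).

For (iii), take a longest ladder for $B$ over $C$, with last term $E$ (or $E=C$
if it is empty). By (ii), after conjugating this ladder over $B\vee C$ we have
$\rk(A/B\vee E)=\rk(A/B\vee C)$. Concatenating ladders gives the inequality
$\ge$. Conversely, suppose $D\subsetneq E\subseteq D\vee A\vee B$. If
$E\subseteq D\vee B$, then $\rk(B/E)<\rk(B/D)$. Otherwise
$\rk(A/B\vee E)<\rk(A/B\vee D)$. So the right-hand side of (iii), as a function
of the base, drops at every step of a ladder for $A\vee B$.
\end{proof}

We say that $A$ and $B$ are \emph{independent} over $C$, and write
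$A\perp_CB$, if $\rk(A/B\vee C)=\rk(A/C)$. By Lemma~\ref{lem:rank},
independence is symmetric, monotone and transitive, and independent conjugates
exist. Moreover, $A\perp_CB$ implies $(A\vee C)\cap(B\vee C)=C$. Chains of
closed subsets of $A$ have length at most $\rk(A)$, so the intersection of two
closed sets is closed. For $A,B\supseteq C$, additivity gives
\begin{equation}\label{eq:submodular}
 \rk(A\vee B/C)+\rk(A\cap B/C)\le\rk(A/C)+\rk(B/C),
\end{equation}
with equality exactly when $A\perp_{A\cap B}B$.

\subsection{Closed sets of rank one}

\begin{lemma}\label{lem:trivial}
If $A_1,\ldots,A_s\supseteq C$ are distinct closed sets of rank one over $C$,
then $\rk(A_1\vee\cdots\vee A_s/C)=s$.
\end{lemma}
\begin{proof}
A minimal subfamily for which this fails has at least three members. Add all
but three of them to $C$. We obtain imaginaries $e_0,e_1,b_1$ of rank one over
$C$, pairwise independent over $C$, each algebraic over $C$ and the other two.

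Using \ref{F2}, choose $e_i,b_i$ for $i\ge2$ so that $(e_{i-1},e_i,b_i)$ is
conjugate over $C$ to $(e_0,e_1,b_1)$ for odd $i$ and to $(e_1,e_0,b_1)$ for
even $i$, and so that $b_i$ is not algebraic over
$C,e_0,b_1,\ldots,b_{i-1}$. Put $C'=C\vee\acl(e_0)$. The $b_i$ are independent
over $C'$, and $e_n$ is algebraic over $C',b_1,\ldots,b_n$. None of the $b_i$
can be omitted here. Otherwise the closure of $C'$ and the remaining ones would
contain $e_0,\ldots,e_{i-1}$ and $e_n,\ldots,e_i$, and hence $b_i$.

For even $n$ the element $e_n$ is conjugate to $e_0$. It is therefore definable
over a real tuple $y$ whose length does not depend on $n$. Fix an even $n$
larger than the number of types of $2|y|$-tuples. Fix $k$ with
$k^2>\rk(C')+nk$. Finally, choose $N$ so that the closure of any $k^2|y|$
points of $M$ contains at most $N$ elements of the sort of $e_0$.

Let $K$ be large. For $i=1,\ldots,n$ in turn, replace $b_i$ by $K$ independent
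conjugates over the closure of $C'$ and all the other current elements. This
gives a family $(b_i^s)_{i\in[n],s\in[K]}$, independent over $C'$, and elements
$g_\omega\in G_{C'}$ for $\omega\in[K]^n$ with $g_\omega b_i=b_i^{\omega_i}$.
Put $e_\omega=g_\omega e_n$ and $y_\omega=g_\omega y$. The $e_\omega$ are
distinct, by independence and because no $b_i$ can be omitted. By the product
Ramsey theorem, we can pass to a subarray indexed by $[N+k]^n$ in which the
type of $y_\omega y_{\omega'}$ depends only on the signs of the numbers
$\omega_i-\omega_i'$.

For $j\in[n]$, let $\alpha_j$ be this type when $\omega_i<\omega_i'$ for
$i\le j$ and $\omega_i=\omega_i'$ for $i>j$. There are $j<j'$ with
$\alpha_j=\alpha_{j'}$. Write $y_{u,v}$ and $e_{u,v}$ for the entries whose
index has $v$ in positions $1,\ldots,j$, has $u$ in positions
$j+1,\ldots,j'$, and has $1$ elsewhere. Order the grid
$\{N+1,\ldots,N+k\}\times[k]$ lexicographically. Fix a point $(u,v)$ of the
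grid, a later point $(u',v')$, and $s<u$. The pairs
\[
 (y_{u,v},y_{u',v'})\quad\text{and}\quad(y_{s,v},y_{u',v'})
\]
have the same type. Indeed, for $u'>u$ they have the same signs, and for $u'=u$
their types are $\alpha_j$ and $\alpha_{j'}$. As the language is binary,
$y_{1,v},\ldots,y_{u,v}$ all have the same type over the set of all later
$y_{u',v'}$. Thus $e_{u,v}$ has more than $N$ conjugates over this set, and is
not algebraic over it.

It follows that the $e_{u,v}$ in the grid generate a closed set of rank at
least $k^2$. But they are algebraic over $C'$ and at most $nk$ of the $b_i^s$.
This contradicts the choice of $k$.
\end{proof}

\subsection{Modularity and distributivity}

The next lemma says that independent parameters create no new closed sets of
rank one.

\begin{lemma}\label{lem:descent}
Suppose that $C\subseteq A\cap D$, that $A\perp_CD$, and that
$D\subseteq E\subseteq A\vee D$ with $\rk(E/D)=1$. Then $E=(A\cap E)\vee D$.
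\end{lemma}
\begin{proof}
Put $r=\rk(A/C)$. We first find a conjugate $A'$ of $A$ over $C$ with
\begin{equation}\label{eq:edge}
 \rk(A\vee A'/C)=2r-1,\qquad (A\vee A')\perp_CD,\qquad
 (A\vee D)\cap(A'\vee D)=E.
\end{equation}
Take $2r^2+1$ conjugates $(D_i,E_i)$ of $(D,E)$ over $A$, with the $D_i$
independent over $A$. Then $A$ and the $D_i$ are jointly independent over $C$.
Let $\bar D=\bigvee_iD_i$. The sets $E_i\vee\bar D$ have rank one over $\bar D$
and lie in $A\vee\bar D$. By Lemma~\ref{lem:trivial} they take at most $r$
values, so $2r+1$ of them equal the same set $\bar E$. Let $A'$ be a conjugate
of $A$ over $\bar E$ with $A'\perp_{\bar E}A$. Then
$\rk(A\vee A'/\bar D)=2r-1$. The $D_i$ are independent over $C$ and
$\rk(A\vee A'/C)\le2r$, so by additivity one of the $2r+1$ selected $D_i$ is
independent from $A\vee A'$ over $C$. For this $i$ we have
$E_i\subseteq(A\vee D_i)\cap(A'\vee D_i)$ and $\rk(A\vee A'/D_i)\ge2r-1$. Now
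\eqref{eq:submodular} gives \eqref{eq:edge} for $(D_i,E_i)$, and conjugating
over $A$ gives it for $(D,E)$.

It suffices to show that $A\cap A'\ne C$, for then $(A\cap A')\vee D$ is a
closed subset of $E$ which properly contains $D$.

Call the images of $(A,A')$ and $(A',A)$ under $G_C$ \emph{edges}. Let $(X,Y)$
be an edge, and let $L\supseteq C$ be independent from $X\vee Y$ over $C$. By
\eqref{eq:submodular}, the set
\[
 [XY]_L=(X\vee L)\cap(Y\vee L)
\]
has rank at most one over $L$. Say that $L$ \emph{splits} the edge if this rank
is one. In that case $[XY]_{L'}=[XY]_L\vee L'$ for every $L'\supseteq L$ which
is also independent from $X\vee Y$ over $C$. Given finitely many edges, a join
of independent conjugates of $D$ splits them all and is independent from their
join over $C$.

Call edges $(X,Y)$ and $(X,Y')$ \emph{parallel} if $[XY]_L=[XY']_L$, where $L$
splits both and is independent from $W=X\vee Y\vee Y'$ over $C$. This does not
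depend on $L$. Indeed, a second choice $L'$ may be conjugated over $W$ so that
$(L\vee L')\perp_CW$. By independence, equality over $L$ and equality over $L'$
are then both equivalent to equality over $L\vee L'$. Hence parallelism is an
equivalence relation on the edges starting at $X$. By Lemma~\ref{lem:trivial}
it has at most $r$ classes. Representing $Y$ by generators in a fixed sort, we
see from \ref{F1} that this relation is definable over $X$. Its finitely many
classes are thus algebraic over $X$, and $G_X$ fixes each of them.

Suppose now that $A\cap A'=C$, and let $a$ generate $A$. The orbit of $a$ under
$\langle G_A,G_{A'}\rangle$ is definable by \ref{F1}. By \ref{F3} its setwise
stabiliser contains $G_C$, so the orbit is $G_Ca$. Hence there are
$g_1,\ldots,g_l\in G_A\cup G_{A'}$ such that $g=g_1\cdots g_l$ satisfies
$gA\perp_CA$. Consider the edges $g_1\cdots g_i(A,A')$ for $0\le i\le l$. Two
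consecutive ones share an end and are conjugate over that end. Choose $L$ which
splits all these edges and is independent from their join over $C$. By the
previous paragraph, they all give the same set $[XY]_L$. Thus
$(A\vee L)\cap(gA\vee L)\ne L$, contrary to $gA\perp_LA$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:binary}]
Let $C\subsetneq A$ be closed, and let $D\subsetneq E$ be the first step of a
longest ladder for $A$ over $C$. Then $A\perp_CD$ and $\rk(E/D)=1$. By
Lemma~\ref{lem:descent}, the set $A\cap E$ has rank one over $C$. Repeating
this gives a chain $C=A_0\subseteq\cdots\subseteq A_r=A$ with
$\rk(A_{i+1}/A_i)=1$.

Let $A,B$ be arbitrary closed sets, and take such a chain for $C=A\cap B$. If
$A$ and $B$ are not independent over $C$, there is a least $i$ with
$A_{i+1}\subseteq A_i\vee B$, and then $B\perp_CA_i$. Lemma~\ref{lem:descent}
gives $A_{i+1}=(B\cap A_{i+1})\vee A_i=A_i$, which is absurd. So equality
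always holds in \eqref{eq:submodular}. As the rank is strictly monotone, the
lattice of closed sets is modular.

If it is not distributive, there are distinct closed sets $X,Y,Z$ with the same
pairwise intersections $C$ and the same pairwise joins. Choose $X_1$ of rank
one over $C$ with $C\subseteq X_1\subseteq X$, and put
$Y_1=(X_1\vee Z)\cap Y$ and $Z_1=(X_1\vee Y_1)\cap Z$. By equality in
\eqref{eq:submodular}, the sets $X_1,Y_1,Z_1$ have rank one over $C$ and their
join has rank two. They are distinct, contradicting Lemma~\ref{lem:trivial}.
Finally, the closed subsets of a closed set form a distributive lattice of
finite length, which is finite.
\end{proof}

\section{Blow-ups and saturated systems}\label{sec:systems}

From now on $\str M$ is distributive and $G$ is amenable. The language is
arbitrary.

\subsection{Blow-ups}

Let $\Lambda$ be the countable set of finitely supported maps
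$\omega\colon P\to\{0,1,2,\ldots\}$, with the action
$(g\omega)(e)=\omega(g^{-1}e)$. We think of $\omega$ as selecting one copy of
each piece.

\begin{definition}
Let $N$ be closed and $p\ge2$. A \emph{$p$-blow-up} of $N$ is a family
$(\iota_\omega)_{\omega\in\Lambda}$ in $G$ such that:
\begin{enumerate}[label=\textup{(B\arabic*)}]
\item\label{B1} if $A\subseteq N$ is closed and $\omega,\omega'$ agree on
$P(A)$, then $\iota_\omega$ and $\iota_{\omega'}$ agree on $A$;
\item\label{B2} if $e\in P(N)$ and $\omega(e),\omega'(e)$ are distinct and less
than $p$, then $\iota_\omega e\notin P(\iota_{\omega'}N)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:blowup}
Every closed set $N$ has a $p$-blow-up for every $p\ge2$.
\end{lemma}
\begin{proof}
Start with $\iota_\omega=\mathrm{id}$ and treat the pieces of $N$ one at a
time. We maintain \ref{B1}, condition \ref{B2} for the treated pieces, and the
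property that $\iota_\omega e=\iota_{\omega'}e'$ implies $e=e'$ for
$e,e'\in P(N)$.

To treat $e_0$, let $N^-$ be the join of the pieces of $N$ which do not contain
$e_0$. Put $Y=\bigvee_\omega\iota_\omega N^-$ and
$Y^+=\bigvee_\omega\iota_\omega N$; these joins are finite. No
$\iota_\omega e_0$ is a piece of $Y$. By \ref{F4}, choose
$\gamma_0,\ldots,\gamma_{p-1}\in G_Y$ such that the sets $\gamma_sY^+$ meet
pairwise in $Y$. Put $\gamma_s=\gamma_0$ for $s\ge p$, and replace
$\iota_\omega$ by $\gamma_{\omega(e_0)}\iota_\omega$. This creates no new
equalities between images of pieces, and gives \ref{B2} for $e_0$. It preserves
\ref{B1}, since a closed subset of $N$ which does not contain $e_0$ lies in
$N^-$.
\end{proof}

Let $(X,\mu)$ be a system. The group acts continuously on $X^\Lambda$ by
$(g\bar x)_\omega=gx_{g^{-1}\omega}$. For a function $\phi$ on $X$ put
$\phi^\omega(\bar x)=\phi(x_\omega)$, so that
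$g(\phi^\omega)=(g\phi)^{g\omega}$.

\begin{lemma}\label{lem:sharp}
There is a system $X^\sharp=(X^\Lambda,\mu^\sharp)$, all of whose coordinates
have law $\mu$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For bounded $\phi_1,\ldots,\phi_l$, any
$\omega_1,\ldots,\omega_l\in\Lambda$ and any $N,p$, the number
$\E\prod_i\phi_i^{\omega_i}$ lies in the closed convex hull of the numbers
$\E\prod_i\iota_{\omega_i}\phi_i$, where $\iota$ ranges over the $p$-blow-ups
of $N$.
\item If $\phi$ is $\cF_A$-measurable and $\omega,\omega'$ agree on $P(A)$,
then $\phi^\omega=\phi^{\omega'}$.
\item If $\phi$ is measurable for $\cF_A$, or for $\cF_t$ with $t$ tidy, then
$\phi^\omega$ is measurable for the corresponding $\sigma$-algebra of
$X^\sharp$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a blow-up $\iota$, let $\nu_\iota$ be the law of
$(\iota_\omega^{-1}x)_{\omega\in\Lambda}$, where $x$ has law $\mu$. Let
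$J_{N,p}$ be the weak$^*$-closed convex hull of the $\nu_\iota$ over all
$p$-blow-ups of $N$. These nonempty compact convex sets decrease as $N$ and $p$
increase. We have $gJ_{N,p}=J_{gN,p}$, because $g\nu_\iota$ comes from the
blow-up $(g\iota_{g^{-1}\omega}g^{-1})_\omega$ of $gN$. By amenability, their
intersection contains an invariant measure $\mu^\sharp$.

On the measures with all marginals equal to $\mu$, integration of
$\prod_i\phi_i^{\omega_i}$ is affine and weak$^*$-continuous, as one sees by
approximating the $\phi_i$ in $L^1(\mu)$ by uniformly bounded continuous
functions. This gives (i). By (i) and \ref{B1}, in the situation of (ii) we
have $\E(\phi^\omega\phi^{\omega'})=\E\phi^2$ for bounded $\phi$, which proves
(ii). If $t$ is tidy and $g\in G_t$, then $g\omega$ and $\omega$ agree on
$P(\acl(t))$. So (ii) gives (iii) for $\cF_t$, and the claim for $\cF_A$
follows.
\end{proof}

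\subsection{Saturation}

For a finite family $\bar t=(t_j)$ of tidy imaginaries, write
$\cD(\bar t)=\bigvee_j\cF_{t_j}$. A system is \emph{saturated} if, for every
such family and every closed set $U$, the conditional expectations onto
$\cF_U$ and $\cD(\bar t)$ commute.

\begin{proposition}\label{prop:saturated}
Every system is a factor of a saturated system.
\end{proposition}
\begin{proof}
Put $X_0=X$ and $X_{n+1}=X_n^\sharp$. The coordinate $\omega=0$ is a factor map
from $X_{n+1}$ to $X_n$. We show that the inverse limit is saturated.
Conditional expectation onto $X_n$ commutes with $G$, so each $\cF_t$ of the
limit is generated by the corresponding $\sigma$-algebras of the $X_n$.

Let $f$ be bounded and $\cF_U$-measurable on some $X_{n_0}$. For $n\ge n_0$,
let $\psi_n=\E(f\mid\cD(\bar t))$, computed in $X_n$. The $\psi_n$ converge to
the same conditional expectation $\psi$ computed in the limit. It suffices to
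prove that $\psi$ is $\cF_U$-measurable, since two orthogonal projections
commute when one preserves the range of the other.

Let $N=U\vee\acl(\bar t)$, and let $\omega$ be the indicator function of
$P(N)\setminus P(U)$. In $X_{n+1}$ we have $f^\omega=f$. So $\psi_n$ and
$\psi_n^\omega$ are $\cD(\bar t)$-measurable functions at the same distance
from $f$. By Pythagoras' theorem,
\[
 \|\psi_{n+1}-\psi_n^\omega\|_2=\|\psi_{n+1}-\psi_n\|_2\longrightarrow0.
\]
For every $2$-blow-up of $N$, the element $\gamma=\iota_0^{-1}\iota_\omega$
lies in $G_U$ and satisfies $N\cap\gamma N=U$. Theorem~\ref{thm:JT} gives
$\langle\psi_n,\gamma\psi_n\rangle=\|\E_U\psi_n\|_2^2$. Hence, by
Lemma~\ref{lem:sharp}(i),
\[
 2\|\psi_n-\E_U\psi_n\|_2^2=\|\psi_n-\psi_n^\omega\|_2^2\longrightarrow0.
 \qedhere
\]
\end{proof}

\subsection{Cubes}

Let $V_1,\ldots,V_k$ be closed subsets of a closed set $V$. Define
\[
 \cN(V;V_1,\ldots,V_k)=
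 \bigvee\{\cF_L: L\text{ closed and }L\cap V\subseteq V_j\text{ for some }j\}.
\]
For each $j$, the sets $L$ with $L\cap V\subseteq V_j$ are closed under joins.
So the $L^2$-space of this $\sigma$-algebra is the closed span of the products
$q_1\cdots q_k$ with $q_j\in L^\infty(\cF_{L_j})$ and
$L_j\cap V\subseteq V_j$.

A \emph{cube} for $(V;V_1,\ldots,V_k)$ is a family $(\gamma_\varepsilon)$ in
$G$, indexed by the nonzero $\varepsilon\in\{0,1\}^k$, such that
$V\cap\gamma_\varepsilon V\subseteq V_j$ whenever $\varepsilon_j=1$. For
$\phi\in L^\infty(\cF_V)$, the product
\[
 \Delta_\gamma\phi=\prod_{\varepsilon\ne0}\gamma_\varepsilon\phi
\]
is measurable for $\cN(V;V_1,\ldots,V_k)$. The next lemma shows that
correlations are detected by cubes, and that they survive when one factor is
moved.

\begin{lemma}\label{lem:cube}
Let $U,T,L_1,\ldots,L_k$ be closed, and let $g\in G_{U\cap T}$ satisfy
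$U\cap gT=U\cap T$. Let $h,v,q_j$ be bounded functions on a system, measurable
for $\cF_U,\cF_T,\cF_{L_j}$ respectively, with $\E(hvq_1\cdots q_k)\ne0$. Put
\[
 V=U\vee gT,\qquad V_j=(U\cap L_j)\vee g(T\cap L_j),\qquad \phi=h\cdot gv.
\]
Then $\langle\phi,\Delta_\gamma\phi\rangle\ne0$ for some cube $\gamma$ for
$(V;V_1,\ldots,V_k)$.
\end{lemma}
\begin{proof}
For $k=0$ this follows from Theorem~\ref{thm:JT}. Let $k\ge1$, assume that all
the functions are bounded by $1$, and put $\delta=\E(hvq_1\cdots q_k)$. For
$s\in[p]^k$ define $\omega_s\in\Lambda$ as follows. If $e$ is a piece of
$U\vee T\vee L_1\vee\cdots\vee L_k$, let $\omega_s(e)$ be an integer which
injectively codes the tuple $(s_j:e\notin P(L_j))$. Elsewhere let $\omega_s$
vanish.

Work in $X^\sharp$. By Lemma~\ref{lem:sharp}(ii), the function
$q_j^{\omega_s}$ does not depend on $s_j$. For every $s$, the function
$(hv)^{\omega_s}\prod_jq_j^{\omega_s}$ has mean $\delta$. Average over $s$ and
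apply the Cauchy--Schwarz inequality $k$ times, once to remove each $q_j$. This
gives the usual box inequality
\[
 \delta^{2^k}\le p^{-2k}\sum_{s^0,s^1\in[p]^k}\
 \E\prod_{\varepsilon\in\{0,1\}^k}(hv)^{\omega_{s^\varepsilon}},
 \qquad s^\varepsilon=(s_1^{\varepsilon_1},\ldots,s_k^{\varepsilon_k}).
\]
The terms with $s^0_j=s^1_j$ for some $j$ contribute at most $k/p$. So for
large $p$ there is a nonzero term with $s_j^0\ne s_j^1$ for all $j$. Fix it,
and write $\omega_\varepsilon=\omega_{s^\varepsilon}$.

This term is $\langle H,K\rangle$, where
$H=\prod_\varepsilon h^{\omega_\varepsilon}$ is $\cF_U$-measurable and
$K=\prod_\varepsilon v^{\omega_\varepsilon}$ is $\cF_T$-measurable. By
Theorem~\ref{thm:JT} in $X^\sharp$,
\[
 \langle H,gK\rangle=\langle H,g\E_{U\cap T}K\rangle
 =\langle H,\E_{U\cap T}K\rangle=\langle H,K\rangle\ne0.
\]
Choose $\omega_\varepsilon'\in\Lambda$ agreeing with $\omega_\varepsilon$ on
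$P(U)$ and with $g\omega_\varepsilon$ on $P(gT)$. This is possible because $g$
fixes $U\cap gT$. Then
$H\cdot gK=\prod_\varepsilon\phi^{\omega'_\varepsilon}$. By
Lemma~\ref{lem:sharp}(i), there is a $p'$-blow-up $\iota$ of $V$, with $p'$
above all values of the $\omega'_\varepsilon$, such that
$\E\prod_\varepsilon\iota_{\omega'_\varepsilon}\phi\ne0$. Put
$\gamma_\varepsilon=\iota_{\omega_0'}^{-1}\iota_{\omega_\varepsilon'}$. If
$\varepsilon_j=1$, then $\omega'_\varepsilon$ and $\omega'_0$ differ on every
piece in $P(V)\setminus P(V_j)$. So $\gamma$ is a cube by \ref{B2}.
\end{proof}

\begin{proposition}\label{prop:witness}
Let $w$ be a tidy generator of $V$, and let $V_1,\ldots,V_k\subseteq V$ be
closed. There are tidy $c_1,\ldots,c_k$ with $\acl(c_j)\cap V=V_j$ such that,
in every saturated system and for every $\phi\in L^\infty(\cF_w)$, the function
$\E(\phi\mid\cN(V;V_1,\ldots,V_k))$ is measurable for
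$\cF_w\cap\cD(\bar c)$.
\end{proposition}
\begin{proof}
By \ref{F1}, the tuples $(\gamma_\varepsilon w)_\varepsilon$ coming from cubes
fall into finitely many $G_V$-orbits. Choose a cube for each orbit. Let $c_j$
consist of a tidy generator of $V_j$ and of all $\gamma_\varepsilon w$ with
$\varepsilon_j=1$, for the chosen cubes. By distributivity,
$\acl(c_j)\cap V=V_j$. In particular,
$\mathcal B=\cF_w\cap\cD(\bar c)$ is contained in
$\cN=\cN(V;V_1,\ldots,V_k)$.

Put $\psi=\E(\phi\mid\cN)-\E(\phi\mid\mathcal B)$. Since $w$ is tidy, $G_w$
preserves $\cN$. So $\psi$ is bounded, measurable for $\cF_w\cap\cN$, and
orthogonal to $L^2(\mathcal B)$. Suppose that $\psi\ne0$. Then it is not
orthogonal to one of the products spanning $L^2(\cN)$. Lemma~\ref{lem:cube},
with $U=V$, $T=\acl(\emptyset)$, $v=1$ and $g=\mathrm{id}$, gives a cube
$\gamma$ with $\langle\psi,\E_w\Delta_\gamma\psi\rangle\ne0$.

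For any cube $\gamma'$, the function $\E_V\Delta_{\gamma'}\psi$ depends only on
the $G_V$-orbit of $(\gamma'_\varepsilon w)_\varepsilon$. It may therefore be
computed from a chosen cube, and so it is $\cD(\bar c)$-measurable by
saturation. The group $G_w$ permutes the cubes by left multiplication, and
hence permutes these functions. Thus
$\E_w\Delta_\gamma\psi=\E_w\E_V\Delta_\gamma\psi$ lies in their closed convex
hull. It is then $\mathcal B$-measurable, a contradiction.
\end{proof}

\section{Moving the witnesses}\label{sec:moving}

The witnesses given by Proposition~\ref{prop:witness} depend on the whole of
$V$. We now replace them by witnesses which can be shared between different
faces. None of the imaginaries constructed in this section depends on the
system.

\subsection{One move at a time}

For a family $\bar t=(t_1,\ldots,t_m)$ of tidy imaginaries we write
$T_j=\acl(t_j)$, and similarly for $\bar t'$. Say that $\bar t'$
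\emph{dominates} $\bar t$ over a closed set $U$ if, in every saturated system,
every $h\in L^\infty(\cF_U)$ orthogonal to $L^2(\cD(\bar t'))$ is orthogonal to
$L^2(\cD(\bar t))$. This relation is transitive, and it is unaffected by
conjugating $\bar t'$ over $U$.

\begin{lemma}\label{lem:move}
Let $g\in G_{U\cap T_1}$ satisfy $U\cap gT_1=U\cap T_1$. Then $\bar t$ is
dominated over $U$ by a family $\bar t'=(t_1',\ldots,t_m')$ with
\[
 U\cap T_j'=U\cap T_j\quad(j\in[m]),\qquad
 \bigcap_jT_j'=g\bigcap_jT_j.
\]
\end{lemma}
\begin{proof}
Let $u_0$ be a tidy generator of $U$. As $G_U$ is normal in $G_{u_0}$, the
product $G_UG_{u_0\bar t}$ is an open subgroup $G_u$ of $G_{u_0}$. By \ref{F1},
$u\in U$, so $u$ is also a tidy generator of $U$. For every
$\psi\in L^2(\cD(\bar t))$, the function $\E_U\psi$ is invariant under $G_U$
and $G_{u_0\bar t}$, and hence is $\cF_u$-measurable.

Put $w=(u,gt_1)$, $V=U\vee gT_1$ and $V_j=(U\cap T_j)\vee g(T_1\cap T_j)$ for
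$2\le j\le m$. Let $t_1'=gt_1$, and let $t_2',\ldots,t_m'$ be given by
Proposition~\ref{prop:witness} for $w$ and $V_2,\ldots,V_m$. Distributivity
gives $U\cap V_j=U\cap T_j$ and $gT_1\cap V_j=g(T_1\cap T_j)$. Since
$T_j'\cap V=V_j$, the two required identities follow.

Suppose that $h\in L^\infty(\cF_U)$ is not orthogonal to $L^2(\cD(\bar t))$.
Then $\langle h,\psi\rangle\ne0$ for some $\psi=vq_2\cdots q_m$ with
$v\in L^\infty(\cF_{t_1})$ and $q_j\in L^\infty(\cF_{t_j})$. The function
$h_0=\E_wh$ is still $\cF_U$-measurable, because $G_w$ preserves $U$. Moreover,
\[
 \langle h_0,\psi\rangle=\langle h_0,\E_U\psi\rangle
 =\langle h,\E_U\psi\rangle=\langle h,\psi\rangle\ne0.
\]
Put $\phi=h_0\cdot gv$ and $\hat\phi=\E(\phi\mid\cN(V;V_2,\ldots,V_m))$. By
Lemma~\ref{lem:cube}, $\hat\phi\ne0$. By Proposition~\ref{prop:witness}, the
function $gv\cdot\hat\phi$ is measurable for both $\cF_w$ and $\cD(\bar t')$.
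Therefore
\[
 \langle h,gv\cdot\hat\phi\rangle=\langle h_0,gv\cdot\hat\phi\rangle
 =\|\hat\phi\|_2^2\ne0,
\]
and $h$ is not orthogonal to $L^2(\cD(\bar t'))$.
\end{proof}

\begin{lemma}\label{lem:path}
Let $K_1,\ldots,K_m$ be closed subsets of $U$ with intersection $K$. Let $Y$
and $Y'$ be closed sets which are conjugate over $K$ and satisfy
$U\cap Y=U\cap Y'=K$. There is a sequence $Y=Y_0,\ldots,Y_l=Y'$ with
$U\cap Y_i=K$ in which any two consecutive terms are conjugate over some $K_j$.
\end{lemma}
\begin{proof}
Let $y$ generate $Y$ and put $\Omega=G_Ky$. Call $z\in\Omega$ \emph{free} from
a closed set $L\supseteq K$ if $\acl(z)\cap L=K$. By distributivity, $z$ is
free from $L\vee L'$ exactly when it is free from both $L$ and $L'$. Join two
elements which are free from $U$ if they are conjugate over some $K_j$, and let
$\Gamma$ be the connected component of $y$. By \ref{F1}, $\Omega$ is definable
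over a generator $\kappa$ of $K$, and $\Gamma$ is definable over a generator
$u$ of $U$ which includes $\kappa$.

Call two $G_\kappa$-translates $(\Gamma_1,U_1)$ and $(\Gamma_2,U_2)$ of
$(\Gamma,U)$ \emph{equivalent} if $\Gamma_1$ and $\Gamma_2$ contain the same
elements free from $U_1\vee U_2$. This relation is transitive. Indeed, an
element free from $U_1\vee U_3$ can be conjugated over $U_1\vee U_3$ to become
free from $U_2$ as well, and this does not change its membership in $\Gamma_1$
or $\Gamma_3$. Let $H\le G_\kappa$ be the stabiliser of the class of
$(\Gamma,U)$. It contains $G_u$, so it is open.

If $g\in G_{K_j}$ and $z$ is free from $U\vee gU$, then $z$ and $g^{-1}z$ are
joined. So $z\in\Gamma$ exactly when $z\in g\Gamma$. Thus $H$ contains every
$G_{K_j}$, and by \ref{F3} it contains $G_K$. Now write $Y'=gY$ with
$g\in G_K$. The element $gy\in g\Gamma$ is free from $U\vee gU$, and therefore
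belongs to $\Gamma$.
\end{proof}

\begin{proposition}\label{prop:relocate}
Let $\bar t$ be a family of tidy imaginaries and let $U$ be closed. Put
$Y=\bigcap_jT_j$ and $K=U\cap Y$. Let $Y'$ be conjugate to $Y$ over $K$, with
$U\cap Y'=K$, and let $Z\supseteq U\vee Y'$ be closed. Then $\bar t$ is
dominated over $U$ by a family $\bar t'$, with the same index set, such that
\[
 \bigcap_jT_j'=Y',\qquad Z\cap T_j'=(U\cap T_j)\vee Y'\quad\text{for all }j.
\]
\end{proposition}
\begin{proof}
Put $K_j=U\cap T_j$ and follow a sequence given by Lemma~\ref{lem:path}.
Suppose that the current family has intersection $Y_{i-1}$, and that
$Y_i=gY_{i-1}$ with, say, $g\in G_{K_1}$. By \ref{F4}, we may compose $g$ with
an element of $G_{K_1\vee Y_i}$ so that $gT_1\cap(U\vee Y_i)=K_1\vee Y_i$. Then
$U\cap gT_1=K_1$. Lemma~\ref{lem:move} gives a dominating family with
intersection $Y_i$ and with the same sets $K_j$. After reaching $Y'$, conjugate
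the family over $U\vee Y'$ so that its pieces outside $U\vee Y'$ avoid $Z$.
\end{proof}

\subsection{Scaffolds}

Fix an integer $n$ and a closed set $B$. A \emph{face} is a closed subset of
$B$ of size at most $n$. For a face $A$, let $\max A$ be the set of its maximal
pieces. For $S\subseteq\max A$, let $A-S$ be the face with pieces
$P(A)\setminus S$, and abbreviate $A-\{a\}$ to $A-a$. Every proper closed
subset of $A$ lies in some $A-a$.

\begin{definition}
A \emph{scaffold} $r$ assigns a tidy imaginary $r(A)$ to each face $A$, in such
a way that the sets $R(A)=\acl(r(A))$ satisfy
\[
 R(A)\cap R(A')=R(A\cap A').
\]
A scaffold $r'$ \emph{extends} $r$ if $R'(A')\cap R(A)=R(A\cap A')$ for all
faces $A,A'$.
\end{definition}

Extension implies $R(A)\subseteq R'(A)$, and it is transitive. For a scaffold
$r$ and a face $A$, put
\[
 \cN_r(A)=\cN\bigl(R(A);(R(A-a))_{a\in\max A}\bigr).
\]

\begin{proposition}\label{prop:scaffold}
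For $1\le k\le n$ and every finite set $\Sigma$ of sorts, there is a finite set
$\Sigma'$ of sorts with the following property. For every $B$, every scaffold
$r$ with sorts in $\Sigma$ has an extension $r'$ with sorts in $\Sigma'$ such
that, in every saturated system, for every face $A$ of size $k$ and every
$f\in L^\infty(\cF_{r(A)})$,
\[
 \E(f\mid\cN_r(A))\quad\text{is measurable for}\quad
 \bigvee_{a\in\max A}\cF_{r'(A-a)}.
\]
\end{proposition}
\begin{proof}
In this proof an imaginary is \emph{bounded} if its sort lies in a finite set
depending only on $n$ and $\Sigma$. A closed set is bounded if it has a bounded
generator, and then its closed subsets are bounded too. When
Proposition~\ref{prop:witness} or~\ref{prop:relocate} is applied to bounded
data, the result can be chosen bounded, because the data lie in finitely many
$G$-orbits. Write $\hat f=\E(f\mid\cN_r(A))$.

For $m=k,k-1,\ldots,0$ we construct a bounded extension $r'$ of $r$ and, for
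each face $A$ of size $k$, a bounded tidy family
$\bar t=(t_a)_{a\in\max A}$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $T_a\cap R'(A)=R'(A-a)$ for every $a\in\max A$;
\item every piece outside $R'(A)$ lies in at most $m$ of the $T_a$;
\item $\hat f$ is $\cD(\bar t)$-measurable for every
$f\in L^\infty(\cF_{r(A)})$.
\end{enumerate}
For $m=k$, take $r'=r$ and apply Proposition~\ref{prop:witness}. It also shows
that $\hat f$ is $\cF_{R(A)}$-measurable. We now pass from $m\ge1$ to $m-1$.

\smallskip\noindent\emph{Extending the scaffold.}
For a face $A$ of size $k$ and an $m$-element set $S\subseteq\max A$, put
$Y_S=\bigcap_{a\in S}T_a$. All these sets have generators in a fixed finite
collection of sorts. For each face $A_0$ of size $k-m$, choose a bounded tidy
$z(A_0)$ which includes $r'(A_0)$ and a representative of every
$G_{R'(A_0)}$-orbit in these sorts. This is possible by \ref{F1}. Put
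$Z(A_0)=\acl(z(A_0))$, and call its pieces outside $R'(A_0)$ \emph{new}. By
\ref{F4}, we can arrange that different faces $A_0$ have disjoint sets of new
pieces, and that no new piece lies in any $R'(A')$. For any face $A'$, let
$r''(A')$ consist of $r'(A')$ and the $z(A_0)$ with $A_0\subseteq A'$. Then
$r''$ is a bounded scaffold extending $r'$.

\smallskip\noindent\emph{Moving the witnesses.}
Fix a face $A$ of size $k$. Conjugate $\bar t$ over $R'(A)$ so that no $T_a$
contains a new piece of $R''(A)$. This preserves (a)--(c), since $\hat f$ is
fixed. For a piece $e$ of $\bigvee_aT_a$ outside $R'(A)$, let $S(e)$ be the set
of $a$ with $e\in P(T_a)$. We treat the $m$-element sets $S\subseteq\max A$ one
at a time. We maintain (a)--(c) and the following condition:
\begin{enumerate}[label=\textup{(\alph*)},start=4]
\item such a piece $e$ lies in $R''(A)$ if and only if $S(e)$ has been treated,
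and in that case it is a new piece of $Z(A-S(e))$.
\end{enumerate}

To treat $S$, put $U=R'(A)\vee\bigvee_{a\notin S}T_a$. By (a) and (b), we have
$U\cap Y_S=R'(A-S)$. The choice of $z(A-S)$ gives a conjugate
$Y_S'\subseteq Z(A-S)$ of $Y_S$ over $R'(A-S)$. By (d), also
$U\cap Y_S'=R'(A-S)$. Apply Proposition~\ref{prop:relocate} to
$(t_a)_{a\in S}$, with $Y'=Y'_S$ and $Z=U\vee R''(A)$. Put $t_a'=t_a$ for
$a\notin S$.

Every piece of $U$ lies in $T_a'$ exactly when it lies in $T_a$. The pieces of
$Y_S'$ outside $U$ have $S(e)=S$. All remaining pieces of the $T_a'$ lie
outside $R''(A)$ and have $S(e)\subsetneq S$. So (a), (b) and (d) are
preserved. The sets $Y_{S'}$ for the other $m$-element sets $S'$ do not change,
since they lie in $U$.

To check (c), put $h=\hat f-\E(\hat f\mid\cD(\bar t'))$. By saturation, $h$ is
$\cF_U$-measurable. Let $q=\prod_{a\notin S}q_a$ with
$q_a\in L^\infty(\cF_{t_a})$. Then $hq$ is bounded, $\cF_U$-measurable and
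orthogonal to $L^2(\bigvee_{a\in S}\cF_{t_a'})$. By domination, it is
orthogonal to $L^2(\bigvee_{a\in S}\cF_{t_a})$. Hence $h$ is orthogonal to
$L^2(\cD(\bar t))$, which contains $\hat f$. So
$\|h\|_2^2=\langle h,\hat f\rangle=0$.

After at most $2^n$ such steps, all sets $S$ have been treated. Replace $t_a$
by $(t_a,r''(A-a))$. By (d), conditions (a)--(c) now hold for $r''$ and $m-1$.

\smallskip
For $m=0$, conditions (a) and (b) say that $t_a\in R'(A-a)$. Add to each
$r'(A')$ the elements of $R'(A')$ in the finitely many sorts used by the $t_a$.
There are boundedly many such elements, and the closures do not change. Now
$\cF_{t_a}\subseteq\cF_{r'(A-a)}$, and (c) gives the result.
\end{proof}

\section{Existence of precompact Ramsey expansions}\label{sec:degrees}

\subsection{Finite Ramsey degrees}

We use the theorem of Ne\v set\v ril--R\"odl and Abramson--Harrington
\cite{NR,AH}: in any finite relational language, the class of all finite
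linearly ordered structures is a Ramsey class.

\begin{proof}[Proof of Theorem~\ref{thm:distributive}]
Fix a real tuple $a$, and let $n$ be the size of $\acl(a)$. Let $c$ be a finite
colouring of $Ga$, let $B_0\subseteq M$ be finite, and put $B=\acl(B_0)$. We
find a translate of $B_0$ on which $c$ takes a number of values bounded in
terms of $a$ alone.

\smallskip\noindent\emph{Labels.}
For each face $A$, choose a tidy generator $r_n(A)$ which is a tuple containing
all points of $A\cap M$ among its entries. There are finitely many orbits of
closed sets of size at most $n$, so the sorts can be taken from a finite set
depending only on $n$. Clearly $r_n$ is a scaffold. For $k=n,\ldots,1$, let
$r_{k-1}$ be the extension of $r_k$ given by Proposition~\ref{prop:scaffold}
for this $k$. For a face $A$ of size $k$, put $w(A)=r_k(A)$.

Order $P(B)$ linearly. This identifies the faces contained in a face $A$ of
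size $k$ with subsets of $[k]$. The \emph{label} $\lambda(A)$ consists of this
family of subsets and the $G$-orbit of the tuple $(w(A'))_{A'\subseteq A}$
indexed by it. The number of possible labels is at most some $\ell$, and the
number of ways to form a member of $Ga$ from the entries of $w(A)$ is at most
some $p$. Neither $\ell$ nor $p$ depends on $B_0$ or on $c$.

\smallskip\noindent\emph{Sampling face by face.}
By amenability, the orbit closure of $c$ carries an invariant probability
measure. Pass to a saturated extension by Proposition~\ref{prop:saturated}. For
one imaginary $w$ from each orbit, choose a $[0,1]$-valued random variable
$\xi_w$ generating $\cF_w$, and put $\xi_{gw}=g\xi_w$. Write
$\xi_A=\xi_{w(A)}$. By invariance, the joint law of $(\xi_{A'})_{A'\subseteq A}$
depends only on $\lambda(A)$. Fix a regular conditional distribution
$\kappa_{\lambda(A)}$ of $\xi_A$ given $(\xi_{A'})_{A'\subsetneq A}$.

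List the faces in order of nondecreasing size. Let $A$ have size $k\ge1$, and
let $A'$ be an earlier face, of size $j\le k$. Then $A\cap A'$ is a proper
closed subset of $A$. Since $r_j$ extends $r_k$,
\[
 \acl(w(A'))\cap R_k(A)=R_k(A\cap A').
\]
So $\xi_{A'}$ is $\cN_{r_k}(A)$-measurable. By
Proposition~\ref{prop:scaffold}, the conditional law of $\xi_A$ given
\emph{all} earlier variables is therefore $\kappa_{\lambda(A)}$. In other
words, the family $(\xi_A)$ can be sampled face by face using these kernels.

Let $\chi_A$ be the list of the random colours of the members of $Ga$ formed
from the entries of $w(A)$, indexed by the positions of these entries. It is
$\cF_{w(A)}$-measurable. Hence $\chi_A=\Phi_{\lambda(A)}(\xi_A)$, where
$\Phi_\lambda$ is a Borel function with finitely many values which depends only
on the label.

\smallskip\noindent\emph{An abstract Ramsey witness.}
Let $\str P$ be the ordered relational structure on $P(B)$ with one relation
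for each label $\lambda$ of a face of positive size. This relation holds on the
increasing enumerations of the sets $P(A)$ with $\lambda(A)=\lambda$. The
substructure induced on $P(A)$ depends only on $\lambda(A)$. Apply the
Ne\v set\v ril--R\"odl theorem once for each label. We obtain a finite ordered
structure $\str Q$ such that, whenever the copies of these substructures are
coloured by values of the functions $\Phi_\lambda$, there is a copy of $\str P$
in which the colour depends only on the label.

Call the image of a set $P(A)$ under an embedding $\str P\to\str Q$ a
\emph{face of $\str Q$}. Embeddings are induced, so it has a well-defined
label, and the faces of $\str Q$ inside it are exactly the images of the faces
contained in $A$. Sample random variables $\eta_F$ on the faces $F$ of $\str Q$
in order of nondecreasing size, using the kernels $\kappa_\lambda$. For every
embedding $\theta\colon\str P\to\str Q$, the family
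$(\eta_{\theta P(A)})_A$ has the same law as $(\xi_A)_A$. So almost surely, for
each of the finitely many embeddings $\theta$, the family
\[
 \bigl(\Phi_{\lambda(A)}(\eta_{\theta P(A)})\bigr)_A
\]
is a value which $(\chi_A)_A$ takes with positive probability.

Fix such an outcome. Colour each face $F$ of $\str Q$ by
$\Phi_{\lambda(F)}(\eta_F)$, and colour any other copies arbitrarily. By the
choice of $\str Q$, there is an embedding $\theta$ on which the colour depends
only on the label. Therefore, with positive probability, $\chi_A$ depends only
on $\lambda(A)$.

Every $a'\in Ga$ with entries in $B_0$ is formed from entries of $w(\acl(a'))$.
So some colouring in the orbit closure of $c$ takes at most $\ell p$ values on
these tuples. It agrees on them with a translate of $c$. Hence $c$ takes at
most $\ell p$ values inside a translate of $B_0$, and the Ramsey degree of $a$
is at most $\ell p$.
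\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The structure $\str M$ is $\omega$-categorical, and it is distributive by
Theorem~\ref{thm:binary}. Theorem~\ref{thm:distributive} gives (i).
Theorem~\ref{thm:zucker} gives (ii) and the metrisability in (iii). The limit
of the expansion class is an expansion of $\str M$. It is $\omega$-categorical
by precompactness, and its automorphism group is extremely amenable by
\cite{KPT}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eppa}]
If a Fra\"iss\'e class has EPPA, then the automorphism group of its limit has
an increasing sequence of compact subgroups with dense union
\cite[Proposition~6.4]{KR}. Such a group is amenable, so
Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
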